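\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{obs}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\per}[1]{\|\partial #1\|}
\newcommand{\sca}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Singular minimal intrinsic graphs and subcalibrations]{Singular minimal intrinsic graphs in Heisenberg groups and subcalibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns intrinsic graphs that minimize the perimeter in the Heisenberg group $\Hn$ with $n\ge2$. We construct explicit algebraic minimizing cones which are intrinsic graphs of a rational function and whose boundary is not a topological manifold. They exist for $n=27$ and for infinitely many other $n$. We also prove that, for every $n\ge2$, minimal intrinsic graphs satisfy no interior gradient estimate.

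To put these results in context, let us recall three facts about Euclidean minimal graphs. They hold in all dimensions and belong to the foundations of the theory of the Bernstein problem (see \cite{BDM}, \cite{DG} and \cite[Chapters 13--17]{Giusti}).
\begin{itemize}
\item[(a)] The gradient of a solution of the minimal surface equation is locally bounded in terms of its oscillation.
\item[(b)] A measurable function which is finite almost everywhere, and whose subgraph minimizes the perimeter, is analytic after modification on a null set.
\item[(c)] A minimizing cone which is monotone in some direction is either a half-space or a cylinder in that direction.
\end{itemize}
Thus Euclidean minimizers may be singular, but minimal graphs are not. We will show that (a), (b) and (c) all fail in higher Heisenberg groups.

We write the points of $\Hn=\R^n\times\R^n\times\R$ as $(x,y,t)$ and use the conventions of \cite{BSV}. The group law and the dilations are
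$$(x,y,t)\cdot(x',y',t')=\bigl(x+x',\,y+y',\,t+t'+2(y\cdot x'-x\cdot y')\bigr),\qquad \delta_\lambda(x,y,t)=(\lambda x,\lambda y,\lambda^2t),$$
and the horizontal left invariant vector fields are
$$X_j=\partial_{x_j}+2y_j\partial_t,\qquad Y_j=\partial_{y_j}-2x_j\partial_t,\qquad j=1,\dots,n.$$
A point $A=(\eta,v,\tau)\in\R^{2n}$, with $v=(x',y')=(x_2,\dots,x_n,y_2,\dots,y_n)$, is identified with the point $\iota(A)=((0,x'),(\eta,y'),\tau)$ of the subgroup $\{x_1=0\}$. The {\it $X_1$-subgraph} of $\phi:\omega\subset\R^{2n}\to\R$ is the set
$$\{\iota(A)\cdot\exp(\lambda X_1):\ A\in\omega,\ \lambda<\phi(A)\},$$
and its {\it $X_1$-graph} is obtained by taking $\lambda=\phi(A)$. The minimal surface equation for $X_1$-graphs is
\begin{equation}\label{MSE}
W^\phi\cdot\left(\frac{W^\phi\phi}{\sqrt{1+|W^\phi\phi|^2}}\right)=0,
\end{equation}
where $W^\phi$ is the list of the $2n-1$ vector fields
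$$\partial_\eta-4\phi\,\partial_\tau,\qquad \tilde X_j=\partial_{x_j}+2y_j\partial_\tau,\qquad \tilde Y_j=\partial_{y_j}-2x_j\partial_\tau\qquad(j=2,\dots,n).$$

Barone Adesi, Serra Cassano and Vittone proved in \cite{BSV} that an entire perimeter minimizing $C^2$ graph in $\mathbb H^1$ is a vertical plane (see also \cite{DGNP}). The regularity assumption was weakened in \cite{GR}, \cite{NSC} and \cite{NSV}. It cannot be removed, because $\mathbb H^1$ contains nonflat minimizing cones which are intrinsic Lipschitz graphs \cite{MSV}, \cite{Young}. These examples exploit the fact that for $n=1$ equation \eqref{MSE} involves a single vector field.

When $n\ge2$ the equation is subelliptic, and Euclidean Lipschitz solutions obtained by vanishing viscosity are smooth \cite{CCM}. One could therefore hope to recover (a), (b) and (c); see \cite{SCV} for the variational theory of intrinsic graphs. As for the Bernstein problem, counterexamples for $n\ge5$ were obtained in \cite{BSV} from those of \cite{BDG}, and a rigidity theorem in $\mathbb H^2$ under structural assumptions was proved in \cite{GPV}. Recently Giovannardi and Verzellesi \cite{GV} found smooth counterexamples for every $n\ge2$.

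All the counterexamples just mentioned for $n\ge2$ are either vertical cylinders over Euclidean minimal hypersurfaces or {\it $t$-graphs}, i.e. graphs of functions $t=u(x,y)$. The same is true of all the minimizing cones that we know from the literature, such as the hyperplane $\{t=0\}$ and the hyperbolic paraboloid (see \cite{PV}). In particular their topological singularities, if any, are Euclidean ones.

Our cones are of a different kind. For a homogeneous cubic polynomial $F$ on $\R^{n-1}$ let
\begin{equation}\label{cone}
E_F:=\Bigl\{(x,y,t)\in\Hn:\ y_1\Bigl(\frac t2+x\cdot y\Bigr)+F(y_2,\dots,y_n)<0\Bigr\}.
\end{equation}
Up to a null set, $E_F$ is the $X_1$-subgraph of
\begin{equation}\label{phiF}
\phi_F(\eta,v,\tau):=-\frac{\tau+2\,x'\cdot y'}{4\eta}-\frac{F(y')}{2\eta^2}\,.
\end{equation}
We will see that $\phi_F$ solves \eqref{MSE} if and only if $F$ is a suitably normalized harmonic {\it radial eigencubic} (Proposition \ref{eigen}). These polynomials were singled out by Hsiang \cite{Hsiang} in his study of Euclidean cubic minimal cones, and are studied in depth in \cite{NTV}.

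Our main result, Theorem \ref{main}, states that $E_F$ minimizes the perimeter in the whole of $\Hn$ when $F$ is Cartan's cubic in $26$ variables or a large enough cubic of Clifford type. These cones are neither vertical cylinders nor $t$-graphs, and their boundary is not a topological manifold at the origin. They are counterexamples to (b) and (c). In Theorem \ref{nograd} we disprove (a) for every $n\ge2$ by a local construction.

We do not settle the strongest question in this direction, namely whether a minimizing graph with {\it bounded} intrinsic gradient $W^\phi\phi$ can be singular, or entire and nonflat, when $n\ge2$. The function $\phi_F$ has poles on $\{\eta=0\}$. The horizontal normal of $E_F$ lies in an open hemisphere almost everywhere, but not in a compact subset of it (see Remark \ref{open}).

Two of our tools come from earlier work. Minimality is proved by subcalibrations, a method which goes back to \cite{BDG} and which we use in the form given in \cite{DPP}. We also work with sets invariant under the left translations by $\{y=0,\ t=0\}$, a symmetry that was used for $t$-graphs in \cite{MSV} and \cite{GV}.

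\section{A subcalibration method for the $\mathbb H$-perimeter}

We write $\nabla u=(X_1u,\dots,X_nu,Y_1u,\dots,Y_nu)$ for the horizontal gradient. For $\xi$ with values in $\R^{2n}$ we put $\dv\xi=\sum_j(X_j\xi_j+Y_j\xi_{n+j})$, and $\Delta=\dv\nabla$. Euclidean gradients and Laplacians are denoted by $D$ and $\Delta_e$.

If $E$ has locally finite $\mathbb H$-perimeter in an open set $\Omega$, its perimeter measure $\per E$ and its horizontal inward unit normal $\nu_E$ satisfy
$$\int_E\dv\varphi\,d\mathcal L^{2n+1}=-\int_\Omega\sca\varphi{\nu_E}\,d\per E\qquad\text{for all }\varphi\in C^1_c(\Omega;\R^{2n}).$$
We call $E$ a {\it minimizer} in $\Omega$ if $\per E(\Omega')\le\per{E'}(\Omega')$ whenever $E\triangle E'\Subset\Omega'\Subset\Omega$ and $\Omega'$ is open. If $E$ has locally finite Euclidean perimeter, then $\per E$ has a locally bounded density with respect to the Euclidean perimeter measure. Where $E=\{u<0\}$ with $u$ smooth and $\nabla u\ne0$, one has $\nu_E=-\nabla u/|\nabla u|$ (see \cite{FSSC}).

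Throughout the paper we use the notation
\begin{equation}\label{coord}
s:=\frac t2+x\cdot y,\qquad \eta:=y_1,\qquad Z:=\{\eta=s=0\}.
\end{equation}
The map $(x,y,t)\mapsto(x,y,s)$ is a polynomial diffeomorphism with constant Jacobian, so $Z$ is a smooth submanifold of codimension two. The next statement is a variant of \cite[Theorem 2.1]{BSV} in which the divergence is only required to have a sign.

\begin{theo}\label{subcal}
Let $E$ have locally finite $\mathbb H$-perimeter in $\Omega$, with $\per E(Z\cap\Omega)=0$. Suppose that $\xi\in C^1(\Omega\setminus Z;\R^{2n})$ satisfies
\begin{itemize}
\item[(i)] $|\xi|\le1$;
\item[(ii)] $\xi=-\nu_E$ at $\per E$-almost every point;
\item[(iii)] $\dv\xi\le0$ a.e. in $E\cap\Omega$ and $\dv\xi\ge0$ a.e. in $\Omega\setminus E$.
\end{itemize}
Then $E$ is a minimizer in $\Omega$.
\end{theo}

\begin{proof}
Let $E\triangle E'\Subset\Omega'\Subset\Omega$; we may assume $\per{E'}(\Omega')<\infty$. Take $\gamma\in C^\infty_c(\Omega';[0,1])$ equal to $1$ on a neighbourhood of the closure of $E\triangle E'$. Let $\kappa_h:=\kappa(h\sqrt{\eta^2+s^2})$, where $\kappa:\R\to[0,1]$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. As $h\to\infty$ we have $\kappa_h\to1$ outside $Z$, and $\int_{\Omega'}|\nabla\kappa_h|\le C/h$.

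Apply the divergence formula to $\varphi=\gamma\kappa_h\xi$ on $E'$ and on $E$. By (i) and (ii),
$$\per{E'}(\Omega')-\int\gamma\kappa_h\,d\per E\ \ge\ \int(\chi_{E'}-\chi_E)\bigl(\kappa_h\dv\xi+\sca{\nabla\kappa_h}\xi\bigr)\,d\mathcal L^{2n+1}.$$
By (iii) the right hand side is at least $-C/h$. We conclude by letting first $h\to\infty$ and then $\gamma\uparrow1$ in $\Omega'$.
\end{proof}

\begin{obs}\label{curv}
On a level set of a smooth function $u$ with $\nabla u\ne0$, the quantity $\dv(\nabla u/|\nabla u|)$ is the horizontal mean curvature. Up to sign it depends only on the level set, and it is preserved by left translations. An $X_1$-graph has zero horizontal mean curvature exactly when \eqref{MSE} holds.

Indeed, in the coordinates $(x_1,A)$, where $\tau=t-2x_1y_1$, we have $X_1=\partial_{x_1}$ and $Y_1=\partial_\eta-4x_1\partial_\tau$, while $X_j=\tilde X_j$ and $Y_j=\tilde Y_j$ for $j\ge2$. Let $u=x_1-\phi(A)$ and $\xi=\nabla u/|\nabla u|$. On the graph $\nabla u=(1,-W^\phi\phi)$. By the chain rule, $\dv\xi$ equals there the opposite of the left hand side of \eqref{MSE} plus $|\nabla u|\sca\xi{X_1\xi}$. The last term vanishes because $|\xi|=1$.
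\end{obs}

\section{Algebraic solutions of the minimal surface equation}

\subsection{The equation for cubic cones}
Let us write $y=(\eta,z)$ with $z=y'\in\R^{n-1}$, and put $r:=|z|$, $\varrho:=|y|$. Since $X_js=2y_j$ and $Y_js=0$, for functions $u,u'$ of $(y,s)$ we have
\begin{equation}\label{grushin}
\sca{\nabla u}{\nabla u'}=D_yu\cdot D_yu'+4\varrho^2\,\partial_su\,\partial_su',\qquad \Delta u=\Delta_{e,y}\,u+4\varrho^2\,\partial_s^2u.
\end{equation}
Given a homogeneous cubic polynomial $F\not\equiv0$ on $\R^{n-1}$, we set
\begin{equation}\label{defs}
f:=\eta s+F(z),\qquad P:=|\nabla f|^2=s^2+|DF|^2+4\eta^2\varrho^2,\qquad \Lambda:=8r^2+12\eta^2.
\end{equation}
Thus $E_F=\{f<0\}$, and $P>0$ outside $Z$. Euler's identity $z\cdot DF=3F$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{CS}
|f|\le\varrho\sqrt P,\qquad |\eta s+3F|\le\varrho\sqrt P.
\end{equation}

At the point $\iota(A)\cdot\exp(\lambda X_1)$ we have $x_1=\lambda$ and $t=\tau+2\eta\lambda$. Hence, if $\eta\ne0$,
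\begin{equation}\label{fgraph}
f=2\eta^2\lambda+\eta\Bigl(\frac\tau2+x'\cdot y'\Bigr)+F(y')=2\eta^2\bigl(\lambda-\phi_F(A)\bigr).
\end{equation}
So $E_F\cap\{\eta\neq0\}$ is the $X_1$-subgraph of the function \eqref{phiF}.

\begin{prop}\label{eigen}
The function $\phi_F$ solves \eqref{MSE} in $\{\eta\ne0\}$ if and only if
\begin{equation}\label{hsiang}
\Delta_eF=0\qquad\text{and}\qquad DF\cdot D|DF|^2=16\,r^2F.
\end{equation}
In this case
\begin{equation}\label{key}
\Delta f=0\qquad\text{and}\qquad\sca{\nabla f}{\nabla P}=2\Lambda f\qquad\text{in }\Hn.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{grushin} we have $\Delta f=\Delta_eF$. Moreover
$$\partial_\eta P=8\eta\varrho^2+8\eta^3,\qquad D_zP=D|DF|^2+8\eta^2z,\qquad\partial_sP=2s.$$
Put $R:=DF\cdot D|DF|^2-16r^2F$. Then
\begin{align*}
\sca{\nabla f}{\nabla P}&=s(8\eta\varrho^2+8\eta^3)+(R+16r^2F+24\eta^2F)+8\varrho^2\eta s\\
&=(16r^2+24\eta^2)(\eta s+F)+R=2\Lambda f+R.
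\end{align*}
It follows that, outside $Z$,
$$P^{3/2}\dv\frac{\nabla f}{|\nabla f|}=P\,\Delta_eF-\frac R2-\Lambda f.$$
By Remark \ref{curv}, $\phi_F$ is a solution if and only if $2P\,\Delta_eF=R$ on $\{f=0,\ \eta\ne0\}$. On this set $\eta\neq0$ and $z$ are arbitrary. For fixed $z$ we have $P\to\infty$ as $\eta\to\infty$, while $\Delta_eF$ and $R$ do not depend on $\eta$. The condition is therefore equivalent to $\Delta_eF=R=0$, and this gives \eqref{key} as well.
\end{proof}

\subsection{Examples of solutions of \eqref{hsiang}}
The following two families are classical (see \cite{NTV}).

\begin{ex}[Cartan cubics]\label{cartan}
Let $\mathbb K$ denote the real numbers, the complex numbers, the quaternions or the octonions. For $z=(a,b,z_1,z_2,z_3)\in\R^2\times\mathbb K^3$ put
\begin{multline*}
F_0(z)=a^3-3ab^2+\tfrac32a\bigl(|z_1|^2+|z_2|^2-2|z_3|^2\bigr)\\
+\tfrac{3\sqrt3}2b\bigl(|z_1|^2-|z_2|^2\bigr)+3\sqrt3\,\mathrm{Re}\bigl((z_1z_2)z_3\bigr).
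\end{multline*}
Cartan proved that $\Delta_eF_0=0$ and $|DF_0|^2=9r^4$, and that in the unit sphere the set $\{F_0<0\}$ is an open tube around $\{F_0=-1\}$, which is a projective plane $\mathbb KP^2$ (see \cite{Cartan} and \cite[Chapter 3]{CR}).

The polynomial $F:=\frac2{3\sqrt3}F_0$ satisfies
\begin{equation}\label{eik}
|DF|^2=\tfrac43\,r^4.
\end{equation}
Hence $DF\cdot D|DF|^2=\frac{16}3r^2\,z\cdot DF=16r^2F$, and \eqref{hsiang} holds. The four choices of $\mathbb K$ correspond to $n=6,9,15,27$.
\end{ex}

\begin{ex}[Cubics of Clifford type]\label{clifford}
Let $A_1,\dots,A_k$, $k\ge2$, be symmetric $m\times m$ matrices with $A_iA_j+A_jA_i=2\delta_{ij}I$. They are necessarily traceless. For $z=(\zeta,u)\in\R^k\times\R^m$ put
$$q_j(u):=A_ju\cdot u,\qquad q=(q_1,\dots,q_k),\qquad F(z):=\zeta\cdot q(u).$$
Then $\Delta_eq_j=0$ and $Dq_i\cdot Dq_j=4\delta_{ij}|u|^2$. So $\Delta_eF=0$ and
$$|DF|^2=|q|^2+4|\zeta|^2|u|^2,\qquad D|DF|^2=\Bigl(8|u|^2\zeta,\ 2\sum_jq_jDq_j+8|\zeta|^2u\Bigr).$$
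Therefore $DF\cdot D|DF|^2=8|u|^2F+8|u|^2F+16|\zeta|^2F$, and \eqref{hsiang} holds with $n=1+k+m$. We will also need
\begin{equation}\label{cliffest}
\Delta_e|DF|^2=16k|u|^2+8m|\zeta|^2,\qquad \bigl|D|DF|^2\bigr|^2\le32\,r^2|DF|^2.
\end{equation}
The identity is a direct computation. The inequality holds because its left hand side is at most $64|u|^4|\zeta|^2+32|q|^2|u|^2+128|\zeta|^4|u|^2$.

Such matrices exist for every $k$ and infinitely many $m$. For $k=23$ they exist whenever $m$ is a positive multiple of $4096$ (see \cite{FKM}).
\end{ex}

\section{Minimality of the cubic cones}

Let $F$ satisfy \eqref{hsiang}. The set $E_F$ is semialgebraic, so it has locally finite Euclidean perimeter. Hence $\per{E_F}(Z)=0$, and $\nu_{E_F}=-\nabla f/\sqrt P$ on $\{f=0\}\setminus Z$. By Theorem \ref{subcal}, $E_F$ is a minimizer in $\Hn$ as soon as we find a smooth field $\xi$ on $\Hn\setminus Z$ with
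\begin{equation}\label{want}
|\xi|\le1,\qquad \xi=\frac{\nabla f}{\sqrt P}\ \text{ on }\{f=0\},\qquad f\dv\xi\ge0.
\end{equation}
The obvious candidate $\nabla f/\sqrt P$ has divergence $-\Lambda f/P^{3/2}$, which has the wrong sign. We correct it by adding to $\nabla f$ a term that vanishes on the cone.

\subsection{The octonionic Cartan cubic}

\begin{theo}\label{mincartan}
Let $n=27$ and let $F$ be the cubic of Example \ref{cartan} built on the octonions. Then $E_F$ is a minimizer in $\mathbb H^{27}$.
\end{theo}

\begin{proof}
Let $G:=s^2+\varrho^4$, which is positive outside $Z$. Suppose that $u(y,s)$ is homogeneous of degree $d$ with respect to the dilations, that is $y\cdot D_yu+2s\,\partial_su=d\,u$. Then \eqref{grushin} gives
\begin{equation}\label{gauge}
\sca{\nabla G}{\nabla u}=4d\,\varrho^2u.
\end{equation}
Moreover $\Delta G=4(n+4)\varrho^2$. The functions $f$, $P$, $G$ have degrees $3$, $4$, $4$ respectively. Define
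$$V:=\nabla f+\frac f{2G}\nabla G,\qquad \Theta:=\frac{\varrho^2f^2}G.$$
From \eqref{key} and \eqref{gauge} we get
$$|V|^2=P+16\,\Theta,\qquad \dv V=\frac12\bigl(12+4(n+4)-16\bigr)\frac{\varrho^2f}G=2(n+3)\frac{\varrho^2f}G.$$
In particular $V\ne0$ outside $Z$, and $\xi:=V/|V|$ satisfies the first two conditions in \eqref{want}.

Since $|V|^2$ has degree $4$, formulas \eqref{key} and \eqref{gauge} give
$$\sca V{\nabla|V|^2}=2\Lambda f+16\sca{\nabla f}{\nabla\Theta}+8\frac{\varrho^2f}G|V|^2.$$
Using $\sca{\nabla f}{\nabla\varrho^2}=2(\eta s+3F)$ we also find
$$\sca{\nabla f}{\nabla\Theta}=\frac fG\Bigl(2\varrho^2P+2f(\eta s+3F)-12\varrho^2\Theta\Bigr).$$
Therefore
\begin{align*}
|V|^3\dv\xi&=|V|^2\dv V-\tfrac12\sca V{\nabla|V|^2}\\
&=\frac fG\Bigl\{2(n+1)\varrho^2|V|^2-\Lambda G-16\varrho^2P-16f(\eta s+3F)+96\varrho^2\Theta\Bigr\}.
\end{align*}
By \eqref{eik} we have $G\le P$, so $\Lambda G\le12\varrho^2P$. By \eqref{CS} we have $f(\eta s+3F)\le\varrho^2P$. The expression in braces is then at least
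$$\bigl(2(n+1)-12-16-16\bigr)\varrho^2P=12\,\varrho^2P\ge0,$$
and \eqref{want} is proved.
\end{proof}

\subsection{Cubics of Clifford type}
In this case $P$ is not comparable with $G$, and we use $P$ itself in the correction.

\begin{theo}\label{minclifford}
Let $F$ be a cubic of Example \ref{clifford} with $k\ge23$ and $m\ge2k$, and let $n=1+k+m$. Then $E_F$ is a minimizer in $\Hn$.
\end{theo}

\begin{proof}
STEP 1. We claim that
\begin{equation}\label{Pest}
\Delta P\ge384\,\varrho^2,\qquad |\nabla P|^2\le128\,\varrho^2P.
\end{equation}
By \eqref{grushin} and \eqref{cliffest},
$$\Delta P=16\varrho^2+16k|u|^2+8m|\zeta|^2+8(n+4)\eta^2\ge16(k+1)\varrho^2,$$
which gives the first inequality. For the second one, note that $|D_y(4\eta^2\varrho^2)|\le16|\eta|\varrho^2$. Using \eqref{cliffest} again,
$$|\nabla P|^2\le16\varrho^2s^2+64r^2|DF|^2+512\,\eta^2\varrho^4\le128\varrho^2P.$$

STEP 2. Outside $Z$ define
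$$V:=\nabla f+\frac f{4P}\nabla P,\qquad\theta:=\frac{\varrho^2f^2}{P^2},\qquad M:=\sqrt{P(1+20\theta)},\qquad\xi:=\frac VM.$$
By \eqref{key}, \eqref{Pest} and $\Lambda\le12\varrho^2$,
$$|V|^2=P+\frac{\Lambda f^2}P+\frac{f^2|\nabla P|^2}{16P^2}\le P+20\,\frac{\varrho^2f^2}P=M^2.$$
So the first two conditions in \eqref{want} hold.

STEP 3. We have
\begin{equation}\label{divxi}
M\dv\xi=\dv V-\frac{\sca V{\nabla P}}{2P}-\frac{10\,\sca V{\nabla\theta}}{1+20\theta}.
\end{equation}
From \eqref{key} we get
\begin{equation}\label{VP}
\dv V=\frac f{4P}\Bigl(2\Lambda+\Delta P-\frac{|\nabla P|^2}P\Bigr),\qquad\sca V{\nabla P}=f\Bigl(2\Lambda+\frac{|\nabla P|^2}{4P}\Bigr).
\end{equation}
Hence \eqref{Pest} gives
\begin{equation}\label{good}
f\Bigl(\dv V-\frac{\sca V{\nabla P}}{2P}\Bigr)=\frac{f^2}P\Bigl(\frac{\Delta P}4-\frac\Lambda2-\frac{3|\nabla P|^2}{8P}\Bigr)\ge42\,\frac{\varrho^2f^2}P.
\end{equation}
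It remains to estimate
$$f\sca V{\nabla\theta}=\frac{f^3}{P^2}\sca V{\nabla\varrho^2}+\frac{2\varrho^2f^2}{P^2}\sca V{\nabla f}-\frac{2\theta}P\,f\sca V{\nabla P}.$$
The last term is nonpositive by \eqref{VP}. Since $|V|\le M$, $|\nabla\varrho^2|=2\varrho$ and $|f|\le\varrho\sqrt P$, each of the first two terms is at most $2\varrho^2f^2P^{-1}\sqrt{1+20\theta}$. Together with \eqref{divxi} and \eqref{good} this yields
$$Mf\dv\xi\ge(42-40)\frac{\varrho^2f^2}P\ge0,$$
which completes the proof of \eqref{want}.
\end{proof}

\section{The regularity problem for minimal intrinsic graphs}

\subsection{Singular entire graphs}

\begin{theo}[Singular minimizing graphs]\label{main}
Let $n=27$, or let $n=24+4096j$ for an integer $j\ge1$. There is a homogeneous cubic polynomial $F$ on $\R^{n-1}$ such that the set $E=E_F$ in \eqref{cone} has the following properties.
\begin{itemize}
\item[(i)] $E$ is a minimizer of the $\mathbb H$-perimeter in $\Hn$, and $\delta_\lambda E=E$ for all $\lambda>0$.
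\item[(ii)] Up to a null set, $E$ is the $X_1$-subgraph of the rational function \eqref{phiF}. The $X_1$-component of $\nu_E$ is strictly negative $\per E$-almost everywhere.
\item[(iii)] $E$ is not monotone in the variable $t$. In particular $\partial E$ is neither a vertical cylinder nor a $t$-graph.
\item[(iv)] In no neighbourhood of the origin is $\partial E$ a topological manifold.
\end{itemize}
If $n=27$, then $\partial E$ is an analytic hypersurface without characteristic points outside the subgroup $\mathbb L=\{y=0,\ t=0\}$, and it is singular at every point of $\mathbb L$.
\end{theo}

\begin{proof}
Take $F$ as in Theorem \ref{mincartan} if $n=27$. Otherwise take $F$ as in Theorem \ref{minclifford}, with $k=23$ and $m=4096j$. Since $f$ is homogeneous, (i) follows from those theorems.

The function $f$ takes both signs near each of its zeros. Outside $Z$ this follows from $P>0$, and on $Z$ it is seen by varying $\eta$ and $s$. So $S:=\partial E=\{f=0\}$.

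The first assertion of (ii) is \eqref{fgraph}. Since $X_1f=2\eta^2$, the $X_1$-component of $\nu_E$ is $-2\eta^2/\sqrt P$. It is negative outside $S\cap\{\eta=0\}$. This is an algebraic set of dimension at most $2n-1$, so it is $\per E$-negligible.

The set $E$ coincides with $\{s<-F/\eta\}$ in $\{\eta>0\}$ and with $\{s>-F/\eta\}$ in $\{\eta<0\}$. This proves (iii).

We prove (iv) by contradiction, using homology with coefficients in $\mathbb Z_2$. If $S$ were a manifold near the origin, by dilation invariance it would be a manifold everywhere. It has dimension $2n$, it is closed in $\R^{2n+1}$, and the dilations contract it to a point. Alexander and Poincar\'e duality give
$$\tilde H_i(\R^{2n+1}\setminus S)\cong H_c^{2n-i}(S)\cong H_i(S)\qquad\text{for all }i\ge0.$$
Hence the complement of $S$ has exactly two components, $\{f<0\}$ and $\{f>0\}$, and both are acyclic.

We now use Smith's theorem: the fixed point set of a smooth involution of a $\mathbb Z_2$-acyclic manifold is $\mathbb Z_2$-acyclic, and in particular nonempty (see \cite[Chapter III]{Bredon}). In the coordinates $(x,\eta,z,s)$, the involution $(\eta,s)\mapsto(-\eta,-s)$ preserves $E$. Its fixed point set in $E$ is $\R^n\times\{F<0\}$, so $\{F<0\}$ is acyclic. For the Cartan cubic this is false, because $\{F<0\}$ is homotopy equivalent to the octonionic projective plane. For a cubic of Clifford type it is false by Smith's theorem again, because $(\zeta,u)\mapsto(\zeta,-u)$ is an involution of $\{F<0\}$ without fixed points. This proves (iv).

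Finally let $n=27$. By \eqref{eik}, $P$ vanishes exactly on $\{y=0,\ s=0\}=\mathbb L$, so $S\setminus\mathbb L$ is analytic and has no characteristic points. The left translations by elements of $\mathbb L$ preserve $y$ and $s$, hence $E$. They act transitively on $\mathbb L$, so (iv) holds at every point of $\mathbb L$.
\end{proof}

\begin{cor}
For $n$ as in Theorem \ref{main}, statements {\rm(b)} and {\rm(c)} of the Introduction are false for $X_1$-graphs in $\Hn$. More precisely:
\begin{itemize}
\item[(i)] there is an almost everywhere finite function on $\R^{2n}$ whose $X_1$-subgraph is a minimizer with a singular boundary;
\item[(ii)] there is a minimizing cone $E$, not a half-space, with $X_1\chi_E\le0$ and $X_1\chi_E\ne0$.
\end{itemize}
\end{cor}

Notice that the cone is invariant under the {\it left} translations by $\exp(\lambda X_1)$. The direction of an intrinsic graph is given instead by the flow of $X_1$, which consists of {\it right} translations. The identity $X_1f=2\eta^2$ measures the difference between the two.

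\subsection{Failure of the gradient estimate for $n\ge2$}
In Euclidean space, a nonnegative component of the normal of a connected minimal hypersurface either vanishes identically or does not vanish at all. The term $\eta s$ in $f$ shows that this is false in $\Hn$. A term of the same type produces bounded local examples in every dimension $n\ge2$.

\begin{theo}\label{nograd}
Let $n\ge2$. There are an open ball $\omega\subset\R^{2n}$ centered at $0$, numbers $h,\varepsilon_0>0$, and continuous functions $\phi_\varepsilon:\omega\to(-h,h)$, $0\le\varepsilon\le\varepsilon_0$, with the following properties.
\begin{itemize}
\item[(i)] The $X_1$-subgraph of each $\phi_\varepsilon$ is a minimizer in
$$\Omega:=\{\iota(A)\cdot\exp(\lambda X_1):A\in\omega,\ |\lambda|<h\}.$$
\item[(ii)] For $\varepsilon>0$ the function $\phi_\varepsilon$ is an analytic solution of \eqref{MSE} in $\omega$, and $|W^{\phi_\varepsilon}\phi_\varepsilon(0)|=\cot\varepsilon$.
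\item[(iii)] The function $\phi_0$ is an analytic solution of \eqref{MSE} in $\omega\setminus\{0\}$, and $|W^{\phi_0}\phi_0(A)|\to\infty$ as $A\to0$.
\end{itemize}
In particular the intrinsic gradient of a smooth minimizing graph cannot be locally bounded in terms of its oscillation, and a continuous minimizing graph need not be locally intrinsic Lipschitz.
\end{theo}

\begin{proof}
STEP 1. We construct a local solution $\psi$ of \eqref{MSE} such that $\tilde X_2\psi$ is nonnegative and has an isolated zero. Write $A=(\sigma,b)$, where $b=y_2$ and $\sigma$ collects the other $2n-1$ coordinates, among which are $a:=x_2$ and $\tau$. In this proof $|\cdot|$ is the Euclidean norm.

Put $p=W^\psi\psi$. Equation \eqref{MSE} is equivalent to
\begin{equation}\label{nondiv}
\sum_{i,j}\Bigl(\delta_{ij}-\frac{p_ip_j}{1+|p|^2}\Bigr)W^\psi_iW^\psi_j\psi=0.
\end{equation}
This is a quasilinear analytic equation in which the coefficient of $\partial_b^2\psi$ is positive. By the Cauchy--Kovalevskaya theorem it has an analytic solution near $0$ with
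$$\psi(\sigma,0)=a|\sigma|^2,\qquad\partial_b\psi(\sigma,0)=n\tau.$$
We have $\psi=O(|A|^2)$ and $p=O(|A|)$. Thus \eqref{nondiv} gives
$$\partial_\eta^2\psi+\Delta_{e,v}\,\psi+4\sum_{j=2}^n\bigl(y_j\partial_{x_j}-x_j\partial_{y_j}\bigr)\partial_\tau\psi=O(|A|^2).$$
Let us evaluate this on $\{b=0\}$. The pure second derivatives in the $2n-2$ variables other than $b$ and $\tau$ add up to $4na$. The sum over $j$ contributes $-4a\,\partial_b\partial_\tau\psi=-4na$. Hence $\partial_b^2\psi(\sigma,0)=O(|\sigma|^2)$, and for some constant $c$
$$\psi=a|\sigma|^2+nb\tau+cb^3+O(|A|^4).$$
It follows that, near the origin,
\begin{equation}\label{pos}
\tilde X_2\psi=\partial_a\psi+2b\,\partial_\tau\psi=|\sigma|^2+2a^2+2nb^2+O(|A|^3)\ge\tfrac12|A|^2.
\end{equation}

STEP 2. In the coordinates of Remark \ref{curv} let $u:=x_1-\psi(A)$. We claim that $\{u<0\}$ is a minimizer in a neighbourhood $U$ of the origin.

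The derivative of $u(\exp(-\mu X_1)\cdot Q)$ with respect to $\mu$ equals $-1$ at $\mu=0$, $Q=0$. So the equation $u(\exp(-\mu X_1)\cdot Q)=0$ defines an analytic function $\mu(Q)$ near $Q=0$, with $\nabla\mu(0)=\nabla u(0)=(1,0,\dots,0)$. The level sets of $\mu$ are left translates of $\{u=0\}$, and $\{\mu<0\}=\{u<0\}$ near the origin. By Remark \ref{curv} the field $\xi=\nabla\mu/|\nabla\mu|$ has zero divergence, and Theorem \ref{subcal} proves the claim.

We take $U$ so small that \eqref{pos} holds there. Then $X_1u=1$ and $-X_2u=\tilde X_2\psi\ge0$ in $U$, and $X_2u$ vanishes only on the $x_1$-axis.

STEP 3. Let $O_\varepsilon$ be the rotation of $\R^n$ in the plane of $e_1,e_2$ which sends $e_1$ to $\sin\varepsilon\,e_1-\cos\varepsilon\,e_2$. The map $\Psi_\varepsilon(x,y,t)=(O_\varepsilon x,O_\varepsilon y,t)$ is an automorphism of $\Hn$ that preserves the perimeter and the horizontal mean curvature. For $u_\varepsilon:=u\circ\Psi_\varepsilon$ and $0\le\varepsilon<\pi/2$ we have
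$$X_1u_\varepsilon=\bigl(\sin\varepsilon\,X_1u-\cos\varepsilon\,X_2u\bigr)\circ\Psi_\varepsilon\ge\sin\varepsilon.$$
Moreover $u_0(\exp(\lambda X_1))=\lambda^3$. We can therefore choose $h$, and then $\omega$ and $\varepsilon_0$, so that $\Psi_\varepsilon(\overline\Omega)\subset U$ and
$$\pm u_\varepsilon\bigl(\iota(A)\cdot\exp(\pm hX_1)\bigr)>0\qquad\text{for }A\in\omega,\ 0\le\varepsilon\le\varepsilon_0.$$

The function $u_\varepsilon$ is strictly increasing along each integral line of $X_1$ in $\Omega$. For $\varepsilon=0$ this holds because an integral line of $X_2$ meets the $x_1$-axis at most once. Hence $\{u_\varepsilon<0\}$ coincides in $\Omega$ with the $X_1$-subgraph of a continuous function $\phi_\varepsilon:\omega\to(-h,h)$, and $\phi_\varepsilon(0)=0$. Statement (i) follows from Step 2.

On the graph of $\phi_\varepsilon$ we have $X_1u_\varepsilon>0$, except at the origin when $\varepsilon=0$. Wherever $X_1u_\varepsilon>0$, the function $\phi_\varepsilon$ is analytic, it solves \eqref{MSE}, and
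$$\sqrt{1+|W^{\phi_\varepsilon}\phi_\varepsilon|^2}=\frac{|\nabla u_\varepsilon|}{X_1u_\varepsilon}.$$
Since $|\nabla u_\varepsilon(0)|=1$ and $X_1u_\varepsilon(0)=\sin\varepsilon$, statements (ii) and (iii) follow.
\end{proof}

\begin{obs}\label{open}
The case of bounded intrinsic gradient is not decided by these examples, and it cannot be decided by another cone of the same algebraic form. Indeed, let $f=\ell(x,y)\,t+C(x,y)$, with $\ell\neq0$ linear and $C$ a homogeneous cubic. The cone $\{f=0\}$ contains the $t$-axis, and there $\nabla f=t\,D\ell$. So the horizontal normal takes two antipodal values, and it cannot stay in a compact subset of an open hemisphere.

We also do not know the smallest $n$ for which a set $E_F$ is a minimizer, nor whether minimizers in $\mathbb H^2$ or $\mathbb H^3$ can have topological singularities.
\end{obs}

\end{document}
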